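\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cN}{\mathcal N}
\newcommand{\bE}{\mathbf E}
\newcommand{\e}{\varepsilon}
\newcommand{\ind}{\mathbf 1}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}}

\title{The liquid phase of the lattice log-gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the log-gas on $L$ equally spaced points of a circle, at a fixed rational density $p/q$. It is predicted to be a liquid for $\beta<2q^2$ and a crystal for $\beta>2q^2$. We prove that in the whole range $\beta<2q^2$ its fluctuations are at least those of the continuous circular $\beta$-ensemble, with the exact constants. At half filling we prove the central limit theorems of the continuous ensemble for every $\beta<8$, even with an added nearest-neighbour repulsion of any strength. For every $\beta>8$ a strong enough repulsion destroys them.
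\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Lattice log-gases}
The \emph{circular $\beta$-ensemble} is the law of $N$ points on the unit circle $\T$ with density proportional to $\prod_{i<j}|u_i-u_j|^\beta$. If $F$ is a smooth real function with Fourier coefficients $F_n$, then $\sum_iF(u_i)-NF_0$ is asymptotically Gaussian \cite{Jo88}, with variance
\begin{equation}\label{sigma}
\sigma^2(F)=\frac2\beta\sum_{n\in\Z}|n||F_n|^2 .
\end{equation}
The number of points in an arc is also asymptotically Gaussian, with variance $\frac{2}{\pi^2\beta}\log N$ \cite{Kil}.

Das and Dimitrov \cite{DD} compare two discretizations of a log-gas. The first, from \cite{BGG}, replaces $|x-y|^\beta$ by a ratio of Gamma functions. It satisfies loop equations, and these lead to its global \cite{BGG,BoGG} and edge \cite{GH} fluctuations. The second keeps $|x-y|^\beta$ and confines the particles to a lattice. Its large deviations \cite{Jo00,Fe} have the same form as those of the first, but no loop equations are known for it. The problem of its fluctuations for $\beta\ne2$ is pointed out in \cite[Section 1.1]{DD}.

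We study the second model in its translation invariant form, due to Gaudin \cite{Gau}. Fix coprime integers $0<p<q$ and put $\rho=p/q$. Let $L$ be a multiple of $q$, $N=\rho L$ and $\omega=e^{2\pi i/L}$. For $\beta>0$ and $J\ge0$, define a measure on the $N$-element subsets of $\Z_L=\Z/L\Z$ by
\begin{equation}\label{model}
\P(\ell_1,\dots,\ell_N)\ \propto\ \prod_{i<j}|\omega^{\ell_i}-\omega^{\ell_j}|^{\beta}\,\exp\big(-J\,\ind\{\ell_i-\ell_j=\pm1\}\big).
\end{equation}
The lattice log-gas is the case $J=0$. We include $J$ to test which conclusions depend on microscopic details.

The lattice can change the fluctuations completely. A crystal of period $q$ has defects of charge $\pm1/q$. Two opposite defects at distance $r$ have energy $\beta q^{-2}\log r$ and entropy $2\log r$. This suggests a transition at
\[
\beta=2q^2,
\]
below which the gas should fluctuate as if there were no lattice. For renormalization group arguments and simulations see \cite{NS,SMP}. In \cite{SMP} the half-filled case, with threshold $8$, appears as a transition of the R\'enyi entropies of the XX spin chain.

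The model with $J=0$ is exactly solvable for $\beta=1,2,4$ \cite{Gau}. For general $\beta$, the closest rigorous work that we know concerns a harmonic relative of \eqref{model}, the discrete Gaussian chain with $1/r^2$ interaction \cite{KH}. That chain is localized at sufficiently low temperature \cite{FZ}. Garban \cite{Gar} showed, for particular couplings, that the integers are invisible in it at sufficiently high temperature. The results below concern \eqref{model} itself and reach the predicted threshold.

\subsection{Main results}
An \emph{arc} $I$ is a set of consecutive sites of $\Z_L$, and $\cN(I)$ is the number of particles in it. All limits are taken as $L\to\infty$ with $p,q,\beta,J$ fixed.

\subsubsection{The liquid phase}

\begin{theorem}\label{T1}
Let $0<\beta<2q^2$ and $J\geq0$.
\begin{enumerate}
\item[(a)] For every real $F\in C^2(\T)$ we have $\liminf\Var\sum_iF(\omega^{\ell_i})\ge\sigma^2(F)$.
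\item[(b)] If $\e>0$ and $I=I_L$ are arcs with $L^\e\le|I|\le L/2$, then
\[
\liminf\frac{\Var\cN(I)}{\log|I|}\ge\frac{2}{\pi^2\beta}.
\]
\end{enumerate}
\end{theorem}

At half filling we identify the fluctuations completely.

\begin{theorem}\label{T2}
Let $\rho=1/2$, $0<\beta<8$ and $J\ge0$.
\begin{enumerate}
\item[(a)] For every real $F\in C^2(\T)$,
\[
\lim\E\exp\Big(\sum_iF(\omega^{\ell_i})-NF_0\Big)=e^{\sigma^2(F)/2}.
\]
\item[(b)] For arcs as in Theorem \ref{T1}(b), the variable $(\cN(I)-|I|/2)/\sqrt{\log|I|}$ converges, in law and with all moments, to a centered Gaussian of variance $2/(\pi^2\beta)$.
\end{enumerate}
\end{theorem}

\subsubsection{Optimality of the threshold}

\begin{theorem}\label{T3}
Let $\rho=1/2$. For each $\beta_1>8$ there is $\lambda<\infty$ such that, whenever $\beta\ge\beta_1$ and $J+\beta/4\ge\lambda$,
\[
\sup_L\ \sup_I\ \Var\cN(I)<\infty .
\]
In this case both conclusions of Theorem \ref{T2} fail.
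\end{theorem}

Thus, at half filling, the continuum central limit theorems hold for every $J\geq0$ if $\beta<8$, and fail for some $J$ if $\beta>8$.

\begin{remark}
The full prediction says more than we prove. For $J=0$, Theorem \ref{T3} gives a crystal only when $\beta$ is large. For $\rho\neq1/2$ we do not prove the upper bounds matching Theorem \ref{T1}, nor crystallization. We do not treat $\beta=2q^2$.
\end{remark}

\subsubsection{Ideas behind the proof}
The main work is the lower bound on the fluctuations. The defects of \eqref{model} have no small parameter, so we do not expand in them. We add artificial defects instead.

Choose $a,b$ with $bp-aq=1$. Inserting a block of $b$ sites carrying $a$ particles creates a defect of charge $-1/q$. Let $m$ be an independent, very dilute gas of insertions and deletions. Applying $m$ and $-m$ to a sample $\eta$ of \eqref{model} gives two configurations $\eta^+$ and $\eta^-$. We show that the joint law of $(\eta^+,\eta^-)$ is a positive semidefinite kernel, up to a negligible error. By the Cauchy--Schwarz inequality, $\eta$ then fluctuates at least as much as $m$. Passing to sums and differences in this way is the device of Ginibre \cite{Gin} and of Regev and Stephens-Davidowitz \cite{RSD}. Here the energy is not quadratic and the state space is not a group, and we establish positivity separately for each pair of mesoscopic segments.

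The gas $m$ is a two-component log-gas with parameter $\theta\approx\beta/(2q^2)$. We show that it screens perfectly when $\theta<1$, as the theory of Schmid \cite{Sch} predicts. For this we compare it with a gas on the circle whose partition functions were expanded in Jack polynomials by Fendley, Lesage and Saleur \cite{FLS}. The resulting sums run over the state space of the discrete $\beta$-ensembles of \cite{BGG,DD}. They have a filled Fermi sea when $\theta<1$, and this is where the number $2q^2$ enters. The comparison uses the Mayer expansion of \cite{BK}, with a gain for neutral clusters in the spirit of \cite{LRV}.

The upper bound in Theorem \ref{T2} comes from reflection positivity \cite{FILS}. Theorem \ref{T3} is reduced to long-range order in the $1/r^2$ Ising chain \cite{IN,DGT}.

\subsection{Outline and notation}
Section \ref{S2} contains a priori estimates. Section \ref{S3} proves the lower bound and Theorem \ref{T1}, using a screening estimate that is established in Section \ref{S4}. Theorems \ref{T2} and \ref{T3} are proved in Section \ref{S5}. Two auxiliary lemmas are postponed to Section \ref{S6}.

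The letters $c,C$ denote positive constants that may change at each occurrence, and $L$ is assumed large. On $\Z_n$ we write $|x|$ for the distance to $0$, $\nabla$ and $\Delta$ for first and second differences, and $\hat f(k)=\sum_xf(x)e^{-2\pi ikx/n}$. For a kernel $V$ we put $V(\xi,\xi')=\sum_{x,y}V(x-y)\xi(x)\xi'(y)$. Define
\[
v_n(x)=-\log|1-e^{2\pi ix/n}|\quad(x\ne0),\qquad v_n(0)=\log n,\qquad \kappa_n(x)=v_n''(x)=\frac{\pi^2}{n^2\sin^2(\pi x/n)} .
\]
By Gauss's digamma theorem, $\hat v_n(k)=\psi(1)-\frac12\psi(k/n)-\frac12\psi(1-k/n)$ for $0<k<n$. This is a positive, strictly convex function of $k/n$, and
\begin{equation}\label{symbol}
\hat v_n(k)=\frac{n}{2|k|}+O(1).
\end{equation}
Summation by parts gives, for any even kernel $V$,
\begin{equation}\label{parts}
V(\nabla d,\nabla d)=\sum_{j<l}\Delta V(l-j)\,(d_l-d_j)^2 .
\end{equation}
Also $\Delta v_n(r)=\int_0^1\int_r^{r+1}\kappa_n(y-x)\,dy\,dx$ for $2\le r\le n-2$.

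We encode a configuration by its occupation variables $\eta\in\{0,1\}^{\Z_L}$. Then
\[
\P(\eta)\propto e^{-V(\eta,\eta)/2},\qquad V=\beta v_L+J\ind_{\{\pm1\}} .
\]
For $f:\R/L\Z\to\R$ put $Y_f=\sum_xf(x)(\eta_x-\rho)$, which has mean zero. We define $\sigma^2(f)$ by \eqref{sigma}, so that
\begin{equation}\label{douglas}
\sigma^2(f)=\frac1{\pi^2\beta}\iint_{0<x<y<L}(f(x)-f(y))^2\kappa_L(y-x)\,dx\,dy .
\end{equation}

\section{A priori estimates}\label{S2}

In this section $\beta>0$ is arbitrary. We show that the density is close to $\rho$ on small scales, and that every finite pattern occurs often. We use the following lemma, proved in Section \ref{S6}.

\begin{lemma}\label{logconc}
Consider a probability measure on $\Z^n/\Z(1,\dots,1)$ with weights $\exp(-\sum_{i<j}U_{ij}(h_j-h_i))$, where each $U_{ij}:\Z\to(-\infty,\infty]$ is convex. Then each $h_j-h_i$ has a log-concave law.
\end{lemma}

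\begin{proposition}\label{apriori}
Fix a finite word $\mathsf A$ in the letters $0,1$, an integer $b\geq1$ and $\gamma>0$. The following hold with probability at least $1-L^{-10}$.
\begin{enumerate}
\item[(i)] Every arc satisfies $|\cN(I)-\rho|I||\le C|I|^{3/4}+C\log^8L$.
\item[(ii)] In every interval $I\subset[0,L)$ of length at least $L^\gamma$, the word $\eta$ contains two copies of $\mathsf A$ starting at multiples of $b$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Part (i).} Let $\eta^*$ be a $q$-periodic configuration. The entropy of $\P$ is at most $L\log2$, so $\E V(\eta,\eta)\le V(\eta^*,\eta^*)+2L\log2$. By \eqref{symbol} and Parseval's identity, this gives $\sum_{k\ne0}\E|\hat\eta(k)|^2/|k|\le CL$. By rotation invariance,
\[
\Var\cN(I)=L^{-2}\sum_{k\neq0}|\hat\ind_I(k)|^2\,\E|\hat\eta(k)|^2\le C\max_{k\neq 0}\frac{|k|}L\min\Big(|I|,\frac L{|k|}\Big)^2\le C|I|.
\]

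Condition on $\eta_0=1$, an event of probability $\rho$, and let $0=x_0<\dots<x_{N-1}<L$ be the particles. Chebyshev's inequality gives $|x_r-r/\rho|\le C\sqrt r$ with probability at least $9/10$. Since $V$ is convex on $\{1,\dots,L-1\}$, Lemma \ref{logconc} shows that $x_r$ is log-concave. Hence $|x_r-r/\rho|>r^{3/4}$ has probability at most $Ce^{-cr^{1/4}}$. A union bound over $r\ge\log^8L$ and over the starting particle proves (i) with probability at least $1-L^{-20}$.

\emph{Part (ii).} Fix $I$ of length $\lceil L^\gamma\rceil$. Let $\eta$ satisfy (i) and contain at most one aligned copy of $\mathsf A$ in $I$.

Take a large constant $n_1$. The number of particles in a window of $n_1$ sites changes by at most one when the window slides. By (i), every stretch of length $\log^{12}L$ therefore contains a window holding $\rho n_1+O(1)$ particles. So $I$ contains at least $cL^\gamma/\log^{12}L$ disjoint such windows. The particles in any one of them can be rearranged to form an aligned copy of $\mathsf A$.

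Do this in $n_2$ of the windows, where $n_2$ is a constant with $\gamma n_2\ge13$. The potential $\sum_yV(x-y)(\eta_y-\rho)$ has increments $O(\log\log L)$. Indeed, the terms with $|x-y|\le\log^{12}L$ contribute that much, and the others contribute $O(1)$ by (i) and summation by parts. Thus the weight changes by a factor of at least $(\log L)^{-C}$.

The new configuration has $O(1)$ aligned copies of $\mathsf A$ in $I$, so it has $O(1)$ preimages. Summing over the choices of windows bounds the probability of all such $\eta$ by $(\log L)^CL^{-\gamma n_2}$. A union bound over $I$ completes the proof.
\end{proof}

\section{Lower bound on the fluctuations}\label{S3}

Throughout this section $\theta_0:=\beta/(2q^2)<1$. Its main result is the following.

\begin{proposition}\label{lower}
Fix $\e\in(0,1)$ and $A\geq1$. There is $c>0$ such that the following holds for large $L$. If $f\in C^2(\R/L\Z)$ satisfies $\|f'\|_1\le A$ and $\|f''\|_1\le AL^{-\e}$, then
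\[
\E Y_f^2\ge\sigma^2(f)-L^{-c}.
\]
If moreover $\sigma^2(f)\le A$, then $\E e^{Y_f}\,\E e^{-Y_f}\ge e^{\sigma^2(f)}-L^{-c}$.
\end{proposition}

\subsection{Proof of Theorem \ref{T1}}
For (a), apply Proposition \ref{lower} to $f(x)=F(\omega^x)$.

For (b), let $f$ be the convolution of $\ind_{[0,|I|)}$ with a smooth probability density at scale $L^{\e'}$, where $\e'<\e$. Then $Y_f$ is an average of translates of $\cN(I)-\rho|I|$. By Jensen's inequality and rotation invariance,
\begin{equation}\label{jensen}
\E\,\varphi(\cN(I)-\rho|I|)\ge\E\,\varphi(Y_f)\qquad\text{for every convex }\varphi .
\end{equation}
From \eqref{sigma}, $\sigma^2(f)=\frac2{\pi^2\beta}\log(|I|L^{-\e'})+O(1)$. Apply Proposition \ref{lower} and let $\e'\to0$. \qed

\subsection{The gas of defects}
For $M\ge3$, $\theta\in(0,1)$ and $z>0$, let $\Q$ be the law on $\{m\in\Z^{\Z_M}:\sum_jm_j=0\}$ given by
\[
\Q(m)\propto e^{-\theta v_M(m,m)}\prod_jI_{m_j}(2z),\qquad I_k(2z)=\sum_{n_+-n_-=k}\frac{z^{n_++n_-}}{n_+!\,n_-!}.
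\]
For $g:\Z_M\to\R$ put
\[
\sigma_M^2(g)=\frac1M\sum_{n\ne0}\frac{|\hat g(n)|^2}{2\theta\,\hat v_M(n)} .
\]
The next statement is proved in Section \ref{S4}.

\begin{proposition}\label{screen}
We always have $\Q[e^{\langle g,m\rangle}]\le e^{\sigma_M^2(g)/2}$ and $\Q(|m_j|\ge k)\le2z^k$ for integers $k\ge1$.

Fix $\e\in(0,1)$ and $A\geq 1$, and put $c_*=\e(1-\theta_0)/8$. Suppose that $\theta$ is close enough to $\theta_0$, that $z\ge M^{-c_*}$, and that $\|\nabla g\|_1\le A$ and $\|\nabla g\|_\infty\le AM^{-\e}$. Then, for large $M$,
\[
\Q[e^{\langle g,m\rangle}]\ge e^{\sigma_M^2(g)/2}(1-M^{-c}),\qquad \Q[\langle g,m\rangle^2]\ge\sigma_M^2(g)-M^{-c}.
\]
\end{proposition}

\subsection{Proof of Proposition \ref{lower}}
Fix integers $0\le a<b$ with $bp-aq=1$, and let $w$ be the word $1^a0^{b-a}$. Let $\gamma\in(0,\e/4]$ be a small number, to be chosen in Step 3, and put
\[
M=\lfloor L^{1-\gamma}\rfloor,\quad D=L/M,\quad \delta=D^{-1/16},\quad\theta=(1+\delta)\theta_0,\quad k_0=\lceil10\gamma^{-1/2}\rceil .
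\]

\step{1} \emph{Marks and orbits.} Choose $B>2k_0b+1$ with $b\mid B+1$, and define
\[
\mathsf A_k=0^B\,1\,w^k\,0\,1^B,\qquad 0\le k\le2k_0 .
\]
Two distinct copies of such words never overlap. Indeed, $0^B$ cannot begin at a later position of $\mathsf A_k$, and no $\mathsf A_k$ is a prefix of another.

A \emph{slot} is a copy of some $\mathsf A_k$ in the linear word $\eta_0\cdots\eta_{L-1}$ that starts at a multiple of $b$. We call $w^k$ its \emph{filler} and $k$ its \emph{count}. Changing counts moves the rest of the word by multiples of $b$, and neither creates nor destroys slots. It also preserves the value, at the start of each slot, of
\[
\iota(x)=q\Big(b\sum_{y<x}\eta_y-ax\Big)=x+qb\sum_{y<x}(\eta_y-\rho).
\]

For $1\le j\le M$, the $j$-th \emph{class} consists of the slots with $\iota-(j-\frac12)D\in[0,D^{7/8}]$. Given $\eta$ with no empty class, we \emph{mark} one slot in each class, independently. A slot of count $k$ is chosen with probability proportional to $\mathsf p(k)=L^{-\gamma(k-k_0)^2}$. Let $k_j$ be the count of the $j$-th mark, and let $\Sigma_j$ be the sum of $\mathsf p$ over the other slots of its class. The marked configuration has probability
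\begin{equation}\label{marked}
\P(\eta)\prod_{j=1}^M\frac{\mathsf p(k_j)}{\Sigma_j+\mathsf p(k_j)} .
\end{equation}

Its \emph{orbit} is the set of marked configurations obtained by changing $(k_j)$ within $\{0,\dots,2k_0\}^M$, keeping $\sum_jk_j$ fixed. They all have $L$ sites and $N$ particles. The orbits partition the marked configurations, and each $\Sigma_j$ is constant on an orbit.

Let $\mathsf e$ be the restriction to $[0,L)$ of the periodic word $www\cdots$. It equals $\eta$ on all fillers. Let $t_j$ be the starting point of the $j$-th marked filler. Let $S_j$ be the segment between the marked fillers $j$ and $j+1$, with indices modulo $M$, so that $S_0$ contains the origin. Let $\zeta_j$ be the restriction of $\eta-\mathsf e$ to $S_j$. Call an orbit \emph{good} if
\begin{enumerate}
\item[(G1)] the marks are in order, $|S_j|=D+O(D^{7/8})$ for all $j$, and both ends of $S_0$ are at distance at least $D/3$ from the origin;
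\item[(G2)] $\sum_{x\in I}\zeta_j(x)=|I|/(bq)+O(D^{3/4})$ for all $j$ and all arcs $I\subset S_j$;
\item[(G3)] $\Sigma_j\ge1$ for all $j$.
\end{enumerate}
These properties depend only on the orbit.

Apply Proposition \ref{apriori} to $\mathsf A_{k_0}$ with exponent $\gamma/2$. Part (i) gives (G1) and (G2), since $\rho-a/b=1/(bq)$. Part (ii) puts two slots of count $k_0$ in each class, which gives (G3). Since $\gamma k_0^2/4\ge25$, we conclude that, with probability at least $1-2L^{-10}$,
\begin{equation}\label{typical}
\text{the orbit is good and }\max_j|k_j-k_0|\le k_0/2 .
\end{equation}

\step{2} \emph{The energy on a good orbit.} Fix an element $k^0$ of the orbit, with functions $\zeta_j$, and put $h_j=\sum_{i\le j}(k_i-k_i^0)$ and $h_0=0$. The element $k$ is the configuration $\mathsf e+\sum_j\zeta_j(\cdot-bh_j)$. Therefore
\[
\tfrac12V(\eta,\eta)=\text{const}+\sum_{0\le j<l<M}U_{jl}(h_l-h_j),\qquad U_{jl}(t)=V\big(\zeta_j+\ind_{j=0}\,\mathsf e,\ \zeta_l(\cdot-bt)\big).
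\]
Write $n=|l-j|$ for the distance in $\Z_M$. On the orbit $|h_l-h_j|\le2k_0n$.

Suppose that $n\geq2$. We claim that, for $t=O(n)$ and each fixed $i\geq 2$,
\begin{equation}\label{diffs}
\Delta U_{jl}(t)=2\theta_0\,\Delta v_M(l-j)\,(1+O(D^{-1/8})),\qquad|\nabla^iU_{jl}(t)|\le C_iD^2(nD)^{-i}.
\end{equation}
The two segments are at distance of order $nD$, and $|\nabla^iV(x)|\le C_i|x|^{-i}$. This gives the second bound. For the first, summation by parts and (G2) replace each $\zeta$ by the density $1/(bq)$, and give
\[
\Delta U_{jl}=\frac{\beta}{q^2}\iint_{S_j\times S_l}\kappa_L(y-x)\,dx\,dy\ (1+O(D^{-1/4})).
\]
By (G1) the integral equals $\Delta v_M(l-j)(1+O(D^{-1/8}))$. The term containing $\mathsf e$ is negligible. Indeed, $\mathsf e(\cdot+b)-\mathsf e$ has total mass zero and is supported within distance $b$ of the origin, so this term adds $O(D(nD)^{-i})$ to $\nabla^iU_{0l}$.

If $n=1$, then $U_{jl}$ is a function of a single count. Its second differences are at most $C\log D$ in absolute value, with $C$ independent of $\gamma$.

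\step{3} \emph{Positive semidefiniteness.} Let $m$ have law $\Q$, with $z$ chosen below, and be independent of the marked configuration. Put $d_j=\sum_{i\le j}m_i$. Let $\mathcal G$ be the event that the orbit is good and that both $k+m$ and $k-m$ lie in $\{0,\dots,2k_0\}^M$. On $\mathcal G$, let $\eta^\pm$ be the element of the orbit with counts $k^\pm=k\pm m$.

We claim that, on each good orbit,
\begin{equation}\label{psd}
\begin{gathered}
\text{the probability of }(k^+,k^-)\text{ equals }\mathsf K(k^+,k^-)\,(1+O(L^{-18})),\\
\text{where $\mathsf K$ is a positive semidefinite kernel.}
\end{gathered}
\end{equation}
By \eqref{marked}, \eqref{parts} and Step 2, this probability is a constant times the indicator of $k^+\equiv k^-\pmod2$, times one factor for each pair $j<l$. By the Schur product theorem, it suffices to treat each factor on a fixed parity class, with relative error $O(L^{-20})$.

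\emph{Adjacent pairs.} The factor attached to the $j$-th mark has the form
\[
e^{-U(k_j)}\,I_{m_j}(2z)\,e^{-\theta\Delta v_M(1)m_j^2},\qquad k_j=\tfrac12(k_j^++k_j^-),\quad m_j=\tfrac12(k_j^+-k_j^-).
\]
Here $U$ includes the $j$-th factor of \eqref{marked}. By Step 2 and (G3), $|\Delta U|\le C_1\gamma\log L$, where $C_1\geq1$ does not depend on $\gamma$. Also $\Delta v_M(1)=O(1)$ and $I_m(2z)\le z^{|m|}I_0(2z)$. Normalize this matrix to have unit diagonal. Its other entries are then at most $CL^{C_1\gamma m^2/2}z^{|m|}$, with $1\le|m|\le k_0$. We choose
\[
z=L^{-C_1\gamma k_0}.
\]
The matrix has bounded size and is diagonally dominant, so it is positive definite. Since $\gamma k_0=O(\sqrt\gamma)$, we can now fix $\gamma$ so small that $z$ satisfies the hypothesis of Proposition \ref{screen} with exponent $\e/2$.

\emph{Pairs at distance $n\geq2$.} Let $nu$ and $nu'$ be the values of $h_l-h_j$ for $k^+$ and $k^-$, so that $|u|,|u'|\le2k_0$. The factor is
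\[
\exp\Big(-U_{jl}\Big(\frac{n(u+u')}2\Big)-\theta n^2\Delta v_M(l-j)\frac{(u-u')^2}4\Big).
\]
Let $n_0$ be a large constant, and replace $U_{jl}$ by its Newton interpolation polynomial of degree $n_0$. By \eqref{diffs} the error is $O(D^{1-n_0})$. Discard factors of the form $\varphi(u)\varphi(u')$. What remains is a symmetric kernel
\[
\exp\Big(\mu uu'+\sum_{i,i'\ge1,\ 3\le i+i'\le n_0}c_{ii'}u^iu'^{\,i'}\Big),\qquad|c_{ii'}|\le CD^{2-i-i'},
\]
where $\mu=\frac12n^2\Delta v_M(l-j)\,(\theta-\theta_0+O(D^{-1/8}))$. Thus $\mu$ is positive and of order $\delta$.

In the variables $x=\sqrt\mu\,u$ and $x'=\sqrt\mu\,u'$, the exponent is $xx'$ plus a polynomial with coefficients $O(D^{-1}\delta^{-3/2})=o(1)$. Take the Taylor polynomial of the kernel, of degree $n_0$ in each of $x$ and $x'$. Its coefficient matrix tends to $\operatorname{diag}(1/i!)_{0\le i\le n_0}$, uniformly in $j,l$, so it is positive definite for large $L$. The Taylor remainder is $O(\delta^{n_0/2})$, because $|x|,|x'|\le C\sqrt\delta$. Taking $n_0$ large proves \eqref{psd}.

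\step{4} \emph{The change in the linear statistic.} Put $g_j=-f(t_j)/q$ and $X=\langle g,m\rangle$. We claim that, on $\mathcal G$,
\begin{equation}\label{linear}
|Y_f(\eta^\pm)-Y_f(\eta)\mp X|\le\mathcal R:=CD^{-1/4}\big(1+\max_jd_j^2\big).
\end{equation}
Indeed, with $\zeta_j$ now taken from $\eta$,
\[
Y_f(\eta^\pm)-Y_f(\eta)=\sum_j\sum_x\zeta_j(x)\big(f(x\pm bd_j)-f(x)\big).
\]
Linearizing $f$ costs $O(\|f''\|_1\max_jd_j^2)$. Since $\sum_j\sup_{S_j}|f'|\le C/D$, property (G2) allows us to replace $b\sum_x\zeta_j(x)f'(x)$ by $(f(t_{j+1})-f(t_j))/q$, at a total cost of $O(D^{-1/4}\max_j|d_j|)$. Summation by parts gives \eqref{linear}.

By the first part of Proposition \ref{screen}, each $d_j$ is sub-Gaussian with variance proxy $C\log M$. Hence $\|\mathcal R\|_2\le L^{-c}$ and $\E e^{\mathcal R}\le1+L^{-c}$.

On a good orbit, $\|\nabla g\|_1\le A$ and $\|\nabla g\|_\infty\le CDL^{-\e}\le M^{-\e/2}$. So the second part of Proposition \ref{screen} applies to $g$. By \eqref{symbol} and \eqref{parts},
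\[
\sigma_M^2(g)=\frac1{2\pi^2\theta}\sum_{j<l}\Delta v_M(l-j)(g_l-g_j)^2+O(\|\nabla g\|_2^2).
\]
By (G1), this is a Riemann sum for \eqref{douglas}, with weights correct up to a factor $1+O(\delta)$. The pairs of equal or adjacent segments contribute $O(DL^{-\e})$ to \eqref{douglas}. On the other pairs, the error made by freezing $f$ on each segment has squared $L^2(\kappa_L)$-norm $O(DL^{-\e})$. As $\sigma^2(f)\le C\log L$, we get
\begin{equation}\label{same}
\sigma_M^2(g)=\sigma^2(f)+O(L^{-c}).
\end{equation}

\step{5} \emph{Conclusion.} We have $\Q(\max_j|m_j|>k_0/2)\le2Mz^{k_0/2}\le L^{-10}$. Together with \eqref{typical}, this shows that $\mathcal G$ fails with probability at most $3L^{-10}$. Write $Y^\pm=Y_f(\eta^\pm)$, and note that $|Y^\pm|\le CL$. By \eqref{psd}, $\E[Y^+Y^-\ind_{\mathcal G}]\ge-CL^{-16}$. Equivalently,
\[
\E[(Y^++Y^-)^2\ind_{\mathcal G}]\ge\E[(Y^+-Y^-)^2\ind_{\mathcal G}]-CL^{-16}.
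\]
By \eqref{linear}, $\|Y_f\|_2\ge\|X\ind_{\mathcal G}\|_2-L^{-c}$. Given a marked configuration in a good orbit, the fourth moment of $X$ is $O(\log^2L)$. Proposition \ref{screen} and \eqref{same} therefore give the first assertion.

For the second, \eqref{psd} and the Cauchy--Schwarz inequality give
\[
\E\big[e^{(Y^+-Y^-)/2}\ind_{\mathcal G}\big]^2\le(1+CL^{-18})\,\E\big[e^{(Y^++Y^-)/2}\ind_{\mathcal G}\big]\,\E\big[e^{-(Y^++Y^-)/2}\ind_{\mathcal G}\big].
\]
Since $\mathcal R$ is independent of $\eta$, the right side is at most $(1+L^{-c})\E e^{Y_f}\E e^{-Y_f}$. The left side is at least $\E[e^{X-\mathcal R}\ind_{\mathcal G}]^2$. When $\sigma^2(f)\le A$, the conditional second moment of $e^X$ is bounded. By Proposition \ref{screen} and \eqref{same}, the left side is then at least $e^{\sigma^2(f)}-L^{-c}$. \qed

\section{Screening in the gas of defects}\label{S4}

In this section we prove Proposition \ref{screen}. All constants are uniform for $\theta$ near $\theta_0$.

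\subsection{The sine-Gordon representation}
Let $I$ be a finite set, $\mathsf C$ a form that is positive definite on the zero-sum vectors of $\R^I$, and $z_j\ge0$. Take a centered Gaussian vector with covariance $\mathsf C$ on zero-sum vectors, and add to it an independent constant, uniform in $[0,2\pi)$. Tilt the law of the resulting field $\Phi$ by $\exp(2\sum_jz_j\cos\Phi_j)$, and write $\bE_{\mathsf C,z}$ for the expectation.

Ginibre's inequality \cite{Gin,FP} states that $\cos\langle f,\Phi\rangle$ and $\cos\langle f',\Phi\rangle$ are nonnegatively correlated whenever $f$ and $f'$ have integer sums. Letting $f'\to0$ shows that $\cos\langle f,\Phi\rangle$ is nonpositively correlated with $\langle f',\Phi\rangle^2$ for zero-sum $f'$. Hence
\begin{equation}\label{ginibre}
\bE_{\mathsf C,z}\cos\langle f,\Phi\rangle\ \text{ increases with each $z_j$ and decreases with }\mathsf C .
\end{equation}

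Write $\bE$ for the case $I=\Z_M$, $\mathsf C=2\theta v_M$, $z_j=z$. Expand $e^{2z\cos\Phi_j}=\sum_kI_k(2z)e^{ik\Phi_j}$. For zero-sum $f$ and $g=\mathsf Cf$ this gives
\begin{equation}\label{dual}
\Q[e^{\langle g,m\rangle}]=e^{\sigma_M^2(g)/2}\,\bE\cos\langle f,\Phi\rangle,\qquad
\bE e^{\langle f,\Phi\rangle}=e^{\mathsf C(f,f)/2}\,\Q[\cos\langle g,m\rangle]\le e^{\mathsf C(f,f)/2}.
\end{equation}

For $1\le R\le M$ put $r=1-R/M$ and $\phi(u)=(u-r)/(1-ru)$. Let $\pi_R$ be the probability vector on $\Z_M$ proportional to the Poisson kernel $|\phi'(e^{2\pi ij/M})|$. Then $\pi_M$ is uniform, and
\[
\pi_R(j)\asymp\frac R{R^2+|j|^2},\qquad\hat\pi_R(n)=r^{|n|}+O(e^{-R/2}).
\]
The key estimate says that the averages $\langle\pi_R,\Phi\rangle$ are close to $2\pi\Z$.

\begin{lemma}\label{pin}
If $z\ge M^{-c_*}$ and $M^{\e/2}\le R\le M$, then $\bE\cos\langle\pi_R,\Phi\rangle\ge1-M^{-c}$ for large $M$.
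\end{lemma}

\begin{proof}[Proof of Proposition \ref{screen}]
The first bound follows from \eqref{dual}. The number $n_+$ of positive charges at site $j$ satisfies $\Q\big[\binom{n_+}k\big]=\frac{z^k}{k!}\bE\cos k\Phi_j$, which gives the second. By \eqref{dual} and its second-order expansion, the other two bounds follow from
\begin{equation}\label{goal}
\bE\langle f,\Phi\rangle^2\le M^{-c},\qquad\text{where }\hat f(0)=0\text{ and }\hat f(n)=\frac{\hat g(n)}{2\theta\hat v_M(n)}\text{ for }n\neq0 .
\end{equation}

Let $M^{\e/2}\le R\le R'\le\min(2R,M)$ and $X=\langle\pi_R-\pi_{R'},\Phi\rangle$. By \eqref{dual} and \eqref{symbol}, $X$ is sub-Gaussian with variance proxy at most
\[
C\sum_{n\geq1}\frac{(r^n-r'^{\,n})^2}n+M^{-10}\le C\log^2(R'/R)+M^{-10}.
\]
We have $|X|\le\operatorname{dist}(X,2\pi\Z)+X^2$. So Lemma \ref{pin} gives $\|X\|_2\le CM^{-c_1}+C\log^2(R'/R)$ for some $c_1>0$.

Now go from $R=M^{\e/2}$ to $M$ in $\lceil M^{c_1/2}\rceil$ geometric steps, and add these bounds. We obtain $\|\langle\pi_R-\pi_M,\Phi\rangle\|_2\le M^{-c}$.

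Put $S(n)=\bE|\hat\Phi(n)/M|^2$. By rotation invariance, $\bE\langle f,\Phi\rangle^2=\sum_{n\ne0}|\hat f(n)|^2S(n)$ for all zero-sum $f$. Since $\hat\pi_R(n)\geq c$ for $|n|\le M/R$, the previous bound gives $\sum_{0<|n|\le M/R}S(n)\le M^{-c}$. Also $S(n)\le C/|n|$ by \eqref{dual}. For the $f$ in \eqref{goal} we have $|\hat f(n)|\le C|\widehat{\nabla g}(n)|\le CA$. Therefore
\[
\bE\langle f,\Phi\rangle^2\le CA^2M^{-c}+CR\|\nabla g\|_2^2\le CA^2(M^{-c}+M^{-\e/2}).\qedhere
\]
\end{proof}

\subsection{Gases on the circle and the proof of Lemma \ref{pin}}
For $u,u'\in\T$ and $s>0$ put
\[
G_s(u,u')=-\theta\log\big(|u-u'|^2+4\sinh^2(s/2)\big),\qquad P_s=-\partial_sG_s=\frac{2\theta\sinh s}{|u-u'|^2+4\sinh^2(s/2)} .
\]
The kernel $P_s$ is $\theta$ times the Poisson kernel, so it is positive semidefinite. Let $\Phi_s$ be the smooth centered Gaussian field with covariance
\[
G_s+\theta s=\int_s^\infty(P_t-\theta)\,dt=2\theta\sum_{k\ge1}\frac{e^{-sk}}k\operatorname{Re}(u\bar u')^k .
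\]

Given $0<s_0\le s_1\le1$, a probability measure $\nu$ on $\T$ and $y\geq1$, consider the grand canonical gas of charges $\pm1$ with activity measure $y\nu$. Like charges interact through $G_{s_0}$ and unlike charges through $-G_{s_1}$. Let $Z_Q$ be its partition function restricted to total charge $Q$.

Fix $\alpha=(1+\theta_0)/2$ and a constant $\Lambda\geq1$, and write $du$ for Haar probability measure. Call $(\nu,s_0,s_1)$ \emph{$\tau$-admissible} if $s_1\le\tau$ and
\begin{equation}\label{adm}
\nu\{u':|u-u'|\le l\}\le\Lambda l^\alpha\quad(u\in\T,\ l\ge s_0),\qquad\Big|\int F\,d\nu-\int F\,du\Big|\le\tau(\|F\|_\infty+\operatorname{Lip}F)
\end{equation}
for all Lipschitz $F$. The next two lemmas are proved in Sections \ref{Sjack} and \ref{Suniv}.

\begin{lemma}\label{jack}
If $\nu=du$ and $s_1\le1/y$, then $\lim_{s_0\to0}Z_1/Z_0\ge1-Cy^{-1/2}$.
\end{lemma}

\begin{lemma}\label{univ}
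There are $c_2\in(0,1)$ and $c>0$ with the following property. If $y=\tau^{-c_2}$, then the ratios $Z_1/Z_0$ of any two $\tau$-admissible triples differ by at most $C\tau^c$.
\end{lemma}

We will also use the following representation. A configuration is a list $\xi=((u_i,\sigma_i))_{i\le n}$ of positions and signs. We identify it with the signed measure $\sum_i\sigma_i\delta_{u_i}$, whose mass is $Q(\xi)$. Put $\dot c_s(i,j)=\sigma_i\sigma_jP_s(u_i,u_j)$, except that $\dot c_s(i,j)=0$ when $\sigma_i\ne\sigma_j$ and $s<s_1$. This is a positive semidefinite matrix. For $t\ge s_0$ define
\[
\begin{gathered}
M_t(\xi)=(2\sinh(t/2))^{-\theta n}\exp\Big(-\sum_{i<j}\int_{s_0}^t\dot c_s(i,j)\,ds\Big),\\
W_t(\Phi)=\sum_{n\geq0}\frac{y^n}{n!}\sum_\sigma\int M_t(\xi)\,e^{i\xi(\Phi)}\,d\nu^{\otimes n}.
\end{gathered}
\]
The series converges, because $M_t\le(2\sinh(s_0/2))^{-\theta n}$.

Let $\varphi$ be uniform in $[0,2\pi)$, and suppose that $t\ge s_1$ and $W_t>0$. Tilt the law of $(\varphi,\Phi_t)$ by $W_t(\varphi+\Phi_t)$, and call the result $\mu_t$. Termwise Gaussian integration gives
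\begin{equation}\label{mut}
\mu_t[\cos\varphi]=e^{-\theta t/2}Z_1/Z_0,\qquad\mu_t[\mathsf L^2]\le\E[\mathsf L^2]
\end{equation}
for every real linear functional $\mathsf L$ of $\Phi_t$. The inequality holds because $M_t\geq0$ and $\E[\mathsf L^2e^{i\xi(\Phi_t)}]\le\E[\mathsf L^2]\,\E[e^{i\xi(\Phi_t)}]$.

\begin{proof}[Proof of Lemma \ref{pin}]
Let $\tau=M^{-c_0}$ with $c_0$ small, and let $I=\{j\in\Z_M:|j|\le R/\tau\}$. Put $\omega_j=e^{2\pi ij/M}$ and $u_j=\phi(\omega_j)$. Let $\pi$ be $\pi_R$ conditioned on $I$, so that $\|\pi-\pi_R\|_1\le C\tau$. Set
\[
\nu=\sum_{j\in I}\pi(j)\delta_{u_j},\qquad s_0=s_1=c'\tau^2/R ,
\]
where $c'$ is a small constant.

The map $\phi$ sends the arc of length $2\pi/M$ centered at $\omega_j$ to an arc of Haar measure $\pi_R(j)(1+O(1/R))$, which is at most $C/R$. Hence $\nu$ gives mass at most $C(l+1/R)$ to a ball of radius $l$. For small $c_0$ we have $1/R\le\min(\tau,Cs_0^\alpha)$. So the triple is $C\tau$-admissible, with a fixed $\Lambda$. By Lemmas \ref{jack} and \ref{univ}, $Z_1/Z_0\ge1-M^{-c}$ for some $y\le1/\tau$.

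For this gas $W_{s_0}(\Phi)=\exp(2\sum_{j}z_j\cos\Phi(u_j))$, where
\[
z_j=y\,\pi(j)\,(2\sinh(s_0/2))^{-\theta}\le C\tau^{-3}R^{\theta-1}\le z
\]
if $c_0$ is small. So under $\mu_{s_0}$ the vector $(\varphi+\Phi_{s_0}(u_j))_{j\in I}$ is a sine-Gordon field with covariance $G_{s_0}(u_j,u_l)$ and activities $z_j\le z$.

Next we compare covariances. Since $|u_j-u_l|^2=|\omega_j-\omega_l|^2|\phi'(\omega_j)||\phi'(\omega_l)|$, on zero-sum vectors $G_{s_0}(u_j,u_l)$ defines the same form as
\[
-\theta\log\big(|\omega_j-\omega_l|^2+b_jb_l\big),\qquad b_j=\frac{2\sinh(s_0/2)}{|\phi'(\omega_j)|}\le\frac{Cc'}M .
\]
Subtract $2\theta v_M(j-l)$. The result has diagonal entries at least $2\theta\log(1/(Cc'))$, and off-diagonal entries $O(c'^2|j-l|^{-2})$. For small $c'$ it is positive definite. By \eqref{ginibre},
\[
\bE\cos\langle\pi,\Phi\rangle\ge\mu_{s_0}\big[\cos(\varphi+\nu(\Phi_{s_0}))\big].
\]

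By \eqref{mut}, $\mu_{s_0}[\cos\varphi]\geq1-M^{-c}$. Also, by \eqref{mut} and \eqref{adm},
\[
\mu_{s_0}[\nu(\Phi_{s_0})^2]\le\int_{s_0}^\infty(P_s(\nu,\nu)-\theta)\,ds\le C\int_0^{\sqrt\tau}s^{\alpha-1}ds+C\tau^2\sum_{k\ge1}ke^{-k\sqrt\tau}\le M^{-c}.
\]
Finally, $\bE\langle\pi-\pi_R,\Phi\rangle^2\le C\tau^2\log M$ by \eqref{dual}. These bounds prove the lemma.
\end{proof}

\subsection{Proof of Lemma \ref{jack}}\label{Sjack}
We first write $Z_0$ and $Z_1$ as sums over partitions, following \cite{FLS}.

Let $\mathsf P_\lambda$ be the monic Jack polynomials with parameter $\theta$. For a partition $\lambda$ with at most $n$ parts, put $\ell_i=\lambda_i+(n-i)\theta$ and $\ell_{ij}=\ell_i-\ell_j$. By \cite[Chapter VI, Section 10]{Mac},
\[
\prod_{i,j}(1-x_ix_j')^{-\theta}=\sum_\lambda b_\lambda\mathsf P_\lambda(x)\mathsf P_\lambda(x'),\qquad
\frac1{n!}\int_{\T^n}\mathsf P_\lambda\overline{\mathsf P_\mu}\prod_{i<j}|u_i-u_j|^{2\theta}du=\delta_{\lambda\mu}\mathsf N^{(n)}_\lambda,
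\]
where
\[
\mathsf N^{(n)}_\lambda=\prod_{i<j}\frac{\Gamma(\ell_{ij}+\theta)\Gamma(\ell_{ij}+1-\theta)}{\Gamma(\ell_{ij})\Gamma(\ell_{ij}+1)},\qquad b_\lambda\mathsf N^{(n)}_\lambda=\prod_{i=1}^n\frac{\Gamma(\ell_i+\theta)}{\Gamma(\theta)\Gamma(\ell_i+1)} .
\]
The last identity is the hook formula for $b_\lambda$, rewritten as in \cite[Section 6.1.2]{DD}.

Let $\varrho=e^{-s_1}$. Two unlike charges have weight $\varrho^\theta|1-\varrho u\bar u'|^{-2\theta}$. As $s_0\to0$, the configurations with $n$ positive and $n'$ negative charges therefore contribute
\[
y^{n+n'}\varrho^{\theta nn'}\sum_\lambda\varrho^{2|\lambda|}\,b_\lambda\mathsf N_\lambda^{(n)}\,b_\lambda\mathsf N_\lambda^{(n')} ,
\]
where $\lambda$ has at most $\min(n,n')$ parts. Let $\mathbb W$ be the set of all vectors $\ell$ as above, of any length $n\geq0$, and define
\[
g(x)=y\varrho^{x+\theta/2}\frac{\Gamma(x+\theta)}{\Gamma(\theta)\Gamma(x+1)},\qquad F(x)=\sum_{\ell\in\mathbb W}\prod_ig(x+\ell_i)^2,\qquad S=\sum_{\ell\in\mathbb W}\prod_ig(\ell_i)g(\ell_i+\theta).
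\]
In the limit, by dominated convergence, $Z_0=F(0)$ and $Z_1=\varrho^{-\theta/2}g(0)S\geq g(0)S$.

\emph{Because $\theta<1$}, the function $g$ is decreasing and log-convex. So $F$ is decreasing, and $\chi(x)=\log(g(x)/g(x+\theta))$ is positive and decreasing. Separating the vectors whose smallest entry is $0$ gives
\[
F(x)=F(x+1)+g(x)^2F(x+\theta).
\]
Since $F(x+1)\le F(x+\theta)\le g(x)^{-2}F(x)$, we obtain
\begin{equation}\label{sea}
g(x)^2F(x+\theta)\ge(1-g(x)^{-2})F(x).
\end{equation}

Let $\E'$ be the expectation on $\mathbb W$ with weights $\prod_ig(\ell_i+\theta)^2/F(\theta)$. Put $T=\sum_i\chi(\ell_i)$ and $T'=\sum_i\chi(\ell_i+\theta)$. Then $S=F(\theta)\E'e^{T}$. Keeping only the vectors with smallest entry $0$, we also have $S\ge g(0)^2e^{-\chi(0)}F(\theta)\E'e^{-T'}$. Multiply these two relations and apply the Cauchy--Schwarz inequality:
\[
g(0)S\ge g(0)^2F(\theta)\,\E'e^{(T-T'-\chi(0))/2}.
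\]

On the event that the $k$ smallest entries are $0,\theta,\dots,(k-1)\theta$, telescoping gives $T-T'\ge\chi(0)-\chi(k\theta)$. This event has probability $F((k+1)\theta)\prod_{j=1}^kg(j\theta)^2/F(\theta)$. By \eqref{sea},
\[
Z_1/Z_0\ge e^{-\chi(k\theta)/2}\big(1-(k+1)g(k\theta)^{-2}\big).
\]
Take $k=\lfloor y^{1/2}\rfloor$. Then $\chi(k\theta)\le s_1+C/k$ and $g(k\theta)\ge cyk^{\theta-1}$, and the lemma follows. \qed

\subsection{Proof of Lemma \ref{univ}}\label{Suniv}
We may assume that $\tau$ is small. Define the Ursell functions $K_t$ by writing $M_t(\xi)$ as the sum, over all partitions of the list $\xi$, of the product of $K_t$ over the blocks.

For one charge, $K_t=(2\sinh(t/2))^{-\theta}\le t^{-\theta}$. For $n\geq2$ charges, differentiation in $t$ gives the recursion of \cite{BK}:
\begin{equation}\label{BK}
K_t(\xi)=-\int^te^{-E_{s,t}(\xi)}\sum_{\{\xi',\xi''\}}P_s(\xi',\xi'')K_s(\xi')K_s(\xi'')\,ds,\qquad E_{s,t}(\xi)=\frac12\int_s^tP_v(\xi,\xi)\,dv\geq0 .
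\end{equation}
The sum is over the splittings of $\xi$ into two nonempty parts. The integral starts at $s_0$ if all signs in $\xi$ agree. Otherwise it starts at $s_1$, and $K_t(\xi)=0$ for $t\le s_1$.

\step{1} \emph{A tree bound.} Let
\[
\mathsf w_t(\xi)=\ind\{Q(\xi)\ne0\}+(\diam\xi/t)^\theta,\qquad e_t(x)=(x+s_0)^{-\theta}(1+x/t)^{2\theta-2}.
\]
We prove by induction on $n$ that, for $s_0\le t\le1$,
\begin{equation}\label{tree}
|K_t(\xi)|\,\mathsf w_t(\xi)\le C_nt^{-\theta}\sum_{\mathcal T}\prod_{ij\in\mathcal T}e_t(|u_i-u_j|),
\end{equation}
where $\mathcal T$ runs over the trees on $\{1,\dots,n\}$. Let $x$ be the distance between the supports of $\xi'$ and $\xi''$. We use three estimates:
\begin{align}
e^{-E_{s,t}(\xi)}\mathsf w_t(\xi)&\le C_n(s/t)^\theta\,\mathsf w_s(\xi),\label{e1}\\
\mathsf w_s(\xi)&\le C(1+x/s)^\theta\max(1,\mathsf w_s(\xi'))\max(1,\mathsf w_s(\xi'')),\label{e2}\\
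|P_s(\xi',\xi'')|&\le C_n\frac s{s^2+x^2}\min(1,\mathsf w_s(\xi'))\min(1,\mathsf w_s(\xi'')).\label{e3}
\end{align}

If $Q(\xi)=0$, then \eqref{e1} is immediate. Otherwise, $P_v(u,u)\ge2\theta/v$ and $P_v(u,u')\geq P_v(u,u)(1-|u-u'|^2/v^2)$ give
\[
P_v(\xi,\xi)\ge\frac{2\theta}v\Big(1-\frac{n^2\diam^2\xi}{v^2}\Big)\qquad\text{for }v\ge n\diam\xi .
\]
Hence $e^{-E_{s,t}}\le C_n((s+\diam\xi)/t)^\theta$, which yields \eqref{e1}. The bound \eqref{e2} is the triangle inequality.

For \eqref{e3}, note that $P_s\le Cs/(s^2+|u-u'|^2)$, and that one derivative in each variable costs a factor $C/s$. If $\mathsf w_s(\xi')<1$, then $\xi'$ is neutral and has diameter less than $s$. The mean value theorem then gains a factor $\diam\xi'/s\le\mathsf w_s(\xi')$. The same applies to $\xi''$.

Insert \eqref{e1}--\eqref{e3} in \eqref{BK}, and use that $e_s\le e_t$ for $s\le t$. The two trees given by the induction hypothesis are joined by a new edge of length $x$. Its weight is at most
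\[
C\int_{s_0}^ts^{1-2\theta}(s+x)^{\theta-2}ds\le Ce_t(x),
\]
as one checks separately for $x<t$ and $x\geq t$, using $0<\theta<1$. This proves \eqref{tree}.

\step{2} \emph{Convergence of the series.} Put $\vartheta=\alpha-\theta>0$, and fix $n_0$ with $(n_0-1)\vartheta\ge6$. By \eqref{adm}, for $s_0\le t\le1$,
\[
\int e_t(|u-u'|)\,\nu(du')\le Ct^{\vartheta},\qquad\int\frac t{t^2+|u-u'|^2}\,\nu(du')\le Ct^{\alpha-1}.
\]
Let $\mathsf a_t(\xi)=\min(1,\mathsf w_t(\xi))$ if $n\le n_0$, and $\mathsf a_t(\xi)=1$ otherwise. Define
\[
\mathsf u_n(t)=\sup_{u_1,\sigma_1}\sum_{\sigma_2,\dots,\sigma_n}\int\mathsf a_t|K_t|\,d\nu(u_2)\cdots d\nu(u_n).
\]
We claim that $\mathsf u_n(t)\le n^{n-2}t^{-\theta}(A_1t^\vartheta)^{n-1}$ for a large constant $A_1$. For $n\le n_0$ this follows from \eqref{tree}.

For $n>n_0$, apply \eqref{e3}, after splitting any part with more than $n_0$ charges into single charges. This gives, with $C$ independent of $n$,
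\[
|P_s(\xi',\xi'')|\le C\,\mathsf a_s(\xi')\mathsf a_s(\xi'')\sum_{i\in\xi',\,j\in\xi''}\frac s{s^2+|u_i-u_j|^2} .
\]
Now use \eqref{BK}, induction, and the identity $\frac12\sum_{j=1}^{n-1}\binom njj^{j-1}(n-j)^{n-j-1}=(n-1)n^{n-2}$. We get
\[
\mathsf u_n(t)\le C(n-1)n^{n-2}A_1^{n-2}\int_0^ts^{(n-1)\vartheta-\theta-1}ds\le\frac{2C}{\vartheta}\,n^{n-2}A_1^{n-2}\,t^{(n-1)\vartheta-\theta}.
\]
This proves the claim once $A_1\ge2C/\vartheta$.

From now on let $t=y^{-2/\vartheta}$. If $c_2$ is small, then $t\ge s_1$. The claim shows that
\begin{equation}\label{mayer}
\log W_t(\Phi)=\sum_{n\geq1}\frac{y^n}{n!}\sum_\sigma\int K_t(\xi)\,e^{i\xi(\Phi)}\,d\nu^{\otimes n}
\end{equation}
converges absolutely, and that the terms with $n>n_0$ add up to $O(t)$, uniformly in $\Phi$. The sum is real by the symmetry $\sigma\to-\sigma$. So $W_t>0$ and $\mu_t$ is defined.

\step{3} \emph{Comparison.} Suppose that $\|\Phi'\|_\infty\le t^{-3}$. In the terms of \eqref{mayer} with $n\le n_0$, replace $e^{i\xi(\Phi)}$ by $e^{i\xi(\Phi)}-\ind\{Q(\xi)=0\}$. This changes $\log W_t$ by a constant. The new factor is at most $Ct^{-2}\mathsf w_t(\xi)$ in modulus.

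Let $l\in[\tau,t]$. Insert a cutoff, with Lipschitz constant $C/l$, that vanishes when two points are within distance $l$ and equals $1$ when all distances exceed $2l$. By \eqref{adm}, the function $e_t$ has bounded norm in $L^{p'}(\nu)$ for some $p'>1$. By \eqref{tree} and H\"older's inequality, the cutoff therefore costs $O(y^{n_0}t^{-3}l^{c'})$, with $c'=\alpha(1-1/p')$.

On the support of the cutoff, $K_t$ is a polynomial in the explicit one- and two-point factors of $M_t$. There the integrand and its Lipschitz constant are $O(l^{-C'})$, where $C'$ depends only on $n_0$. Setting $s_0=s_1=0$ in these factors, and then replacing $\nu$ by $du$, costs $O(y^{n_0}\tau l^{-C'})$. What remains does not depend on the admissible triple.

Take $l=\tau^{1/(2C')}$, and then take $c_2$ small. We have shown that, for two admissible triples, $\log W_t-\log\widetilde W_t$ is constant up to $O(\tau^c)$ on the set $\{\|\Phi'\|_\infty\le t^{-3}\}$.

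Applying \eqref{mut} to the Fourier coefficients of $\Phi_t$ gives
\[
\mu_t[\|\Phi_t'\|_\infty]\le C\sum_{k\geq1}\sqrt k\,e^{-tk/2}\le Ct^{-3/2},
\]
and likewise for $\tilde\mu_t$. So the set above has probability at least $1-Ct$ under both measures. Hence $\mu_t$ and $\tilde\mu_t$ are within $C\tau^c$ in total variation, and \eqref{mut} completes the proof. \qed

\section{Half filling}\label{S5}

In this section $\rho=1/2$ and $\mathsf s_x=\eta_x-\frac12$. The law of $\mathsf s$ is proportional to $e^{-V(\mathsf s,\mathsf s)/2}$ on $\{\sum_x\mathsf s_x=0\}$. It is invariant under $\mathsf s\to-\mathsf s$.

\subsection{Proof of Theorem \ref{T2}}
The upper bound is an instance of Gaussian domination \cite{FILS}. We include the argument for our kernel.

\begin{lemma}\label{upper}
For all $\beta>0$, $J\geq0$ and $f:\Z_L\to\R$,
\[
\log\E e^{Y_f}\le\frac1{\beta L^2}\sum_{k}|k||\hat f(k)|^2+C\|\nabla f\|_2^2+\|\Delta f\|_1 .
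\]
\end{lemma}

\begin{proof}
Let $\tilde V=V-\hat V(L/2)\ind_{\{0\}}$, which annihilates the vector $(-1)^x$. For $\mathsf b\in\R^{\Z_L}$ put
\[
Z(\mathsf b)=\sum_{\mathsf s\in\{\pm1/2\}^L}\ind\Big\{\sum_x(\mathsf s_x+\mathsf b_x)=0\Big\}\,e^{-\tilde V(\mathsf s+\mathsf b,\,\mathsf s+\mathsf b)/2}.
\]
For $0<t<L$ we have
\[
v_L(t)=-\log2+\int_0^\infty\frac{\cosh(\lambda(t-L/2))-1}{\lambda\sinh(\lambda L/2)}\,d\lambda ,
\]
as one sees by differentiating twice. Since $J\ge0$, the matrix $V^*(x,x')=V(x+x'-1)$, $1\le x,x'\le L/2$, is therefore nonnegative on zero-sum vectors. Consequently the kernel $\ind\{\sum\xi=\sum\xi'\}\exp V^*(\xi,\xi')$ is positive semidefinite.

This kernel is the coupling between the two halves of the circle, written in the variables $\xi(x)=(\mathsf s+\mathsf b)_x$ and $\xi'(x)=-(\mathsf s+\mathsf b)_{1-x}$. By the Cauchy--Schwarz inequality, $Z(\mathsf b)^2\le Z(\mathsf b^+)Z(\mathsf b^-)$. Here $\mathsf b^\pm$ extend the two halves of $\mathsf b$ by odd reflection. The same holds for reflection through any bond.

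Maximize $Z$ over the finite set of vectors with entries in $\{\pm\mathsf b_x:x\in\Z_L\}$. Reflections of a maximizer are maximizers. Reflecting repeatedly at the end of an alternating run produces a maximizer proportional to $(-1)^x$. There $Z$ equals $Z(0)$. Hence $Z(\mathsf b)\le Z(0)$ for all $\mathsf b$.

Let $f_1=f+\frac14\Delta f$, so that $\hat f_1(k)=\cos^2(\pi k/L)\hat f(k)$ and $|Y_f-Y_{f_1}|\le\|\Delta f\|_1$. Choose a zero-sum $\mathsf b$ such that $\tilde V\mathsf b+f_1$ is constant. Then $Z(\mathsf b)\le Z(0)$ reads
\[
\log\E e^{Y_{f_1}}\le\frac1{2L}\sum_{k\ne0,L/2}\frac{\cos^4(\pi k/L)\,|\hat f(k)|^2}{\hat V(k)-\hat V(L/2)} .
\]
By strict convexity the denominator is at least $c\cos^2(\pi k/L)$. By \eqref{symbol} it equals $\beta L/(2|k|)+O(1)$. So the coefficient of $|\hat f(k)|^2$ in the sum is at most $2|k|/(\beta L)+Ck^2/L^2$.
\end{proof}

For (a), take $f(x)=F(\omega^x)$. Then $Y_f=\sum_iF(\omega^{\ell_i})-NF_0+o(1)$. Lemma \ref{upper} gives $\limsup\E e^{Y_f}\le e^{\sigma^2(F)/2}$. Since $\E e^{Y_f}=\E e^{-Y_f}$, Proposition \ref{lower} gives the matching lower bound.

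For (b), fix $t\in\R$ and apply Lemma \ref{upper} to $t\ind_I/\sqrt{\log|I|}$. It bounds the Laplace transform above by $\exp(t^2/(\pi^2\beta)+o(1))$. The matching lower bound follows from \eqref{jensen} and Proposition \ref{lower}, on letting $\e'\to0$. Convergence of the Laplace transforms proves (b). \qed

\subsection{Proof of Theorem \ref{T3}}
We use a finite-volume form of a theorem of Imbrie and Newman \cite{IN}. It is proved in Section \ref{S6}.

\begin{lemma}\label{FK}
Consider the random-cluster model on $\{1,\dots,n\}$ with cluster weight $2$ and free boundary conditions. Give the edge $\{x,y\}$ the parameter $1-e^{-\mu/(x-y)^2}$ if $|x-y|\ge2$, and $1-e^{-\lambda'}$ if $|x-y|=1$. Let $\mu>1$ and $\alpha<1$. If $\lambda'$ is large enough, then for every $n$ there is, with probability at least $\alpha$, a cluster of at least $\alpha n$ vertices.
\end{lemma}

Write $\mathsf s_x=H_x-H_{x-1}$, where $H_x\in\Z$ for even $x$ and $H_x\in\Z+\frac12$ for odd $x$. By \eqref{parts}, the weight of $H$ is
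\[
\exp\Big(-\frac12\sum_{x<y}\Delta V(y-x)(H_y-H_x)^2\Big),\qquad\text{subject to }|H_{x+1}-H_x|=\tfrac12 .
\]
The nearest-neighbour terms are constant. For $2\le r\le L-2$ we have $\Delta V(r)\ge\beta/r^2$, and $\Delta V(2)\ge J+\beta/4$. In particular, Lemma \ref{logconc} applies to $H$.

Let $x,y$ be odd sites, and fix the additive constant by giving equal weight to $H_x=\frac12$ and $H_x=-\frac12$. Since $H_y-H_x$ is symmetric,
\[
\E[\operatorname{sgn}H_x\operatorname{sgn}H_y]=\P(H_y=H_x).
\]

Given $|H|$, the signs of the nonzero heights form a ferromagnetic Ising model. Its couplings are $\Delta V(x'-y')|H_{x'}||H_{y'}|$, and they are infinite between neighbours. On odd sites $|H|\ge\frac12$. So two odd sites at distance $2r$ have coupling at least $\beta_1/(16r^2)$, and at least $\lambda/4$ if $r=1$.

By Griffiths' inequality and the Edwards--Sokal coupling, $\P(H_y=H_x)$ is at least the probability that $x$ and $y$ are connected in the model of Lemma \ref{FK} on the $L/2$ odd sites. The parameters are $\mu=\beta_1/8>1$ and $\lambda'=\lambda/2$.

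Take $\alpha^3=0.9$ and $\lambda$ large. The average of $\P(H_y=H_x)$ over odd $x,y$ is then at least $0.9$. So $\P(H_{2r+1}=H_1)\ge\frac12$ for more than half of the $r\in\Z_{L/2}$. For these $r$, symmetry and log-concavity give $\Var(H_{2r+1}-H_1)\le C$. Every element of $\Z_{L/2}$ is a sum of two such $r$, so $\Var\cN(I)\le C$ for all arcs.

This contradicts conclusion (b) of Theorem \ref{T2}. Summation by parts also gives $\Var\sum_iF(\omega^{\ell_i})\le C\|F'\|_1^2$. Since $\sigma(F)/\|F'\|_1$ is unbounded on $C^2(\T)$, conclusion (a) fails as well. \qed

\section{Appendix}\label{S6}

\subsection{Proof of Lemma \ref{logconc}}
Results of this kind appear in \cite{She}. The weight $\mathsf W$ is invariant under adding constants, and convexity gives $\mathsf W(h)\mathsf W(h')\le\mathsf W(h\vee h')\mathsf W(h\wedge h')$.

Let $P(k)$ be the probability that $h_j-h_i=k$, and let $l\ge2$. If $(h_i,h_j)=(0,k+l)$ and $(h'_i,h'_j)=(1,k+1)$, then $h\vee h'$ and $h\wedge h'$ take the values $(1,k+l)$ and $(0,k+1)$ at $(i,j)$. The four functions theorem \cite{AD} gives
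\[
P(k+l)P(k)\le P(k+l-1)P(k+1).
\]
So $P$ is log-concave and its support is an interval. \qed

\subsection{Proof of Lemma \ref{FK}}
We follow the renormalization argument of Duminil-Copin, Garban and Tassion \cite{DGT}. We may assume that $\alpha>3/4$ and $\mu\alpha^2>1$.

Call an interval of length $2K$ \emph{$a$-good} if the edges inside it form a cluster of at least $2aK$ vertices, and \emph{bad} otherwise. Let $P(K,a)$ be the probability of being bad under the free measure on that interval. By comparison of boundary conditions, $P(K,a)$ also bounds the conditional probability of being bad given all other edges. We claim that there is $n_*$ such that, for $a\ge\alpha$ and integers $n\ge n_*$,
\begin{equation}\label{renorm}
P(nK,\,a-2n_*/n)\le\tfrac1{100}P(K,a)+2n^2P(K,a)^2 .
\end{equation}

Cover $[-nK,nK)$ by the blocks $[(i-1)K,(i+1)K)$ with $|i|<n$. The large clusters of consecutive good blocks intersect, because $a>3/4$. If no block is bad, the whole interval is $a$-good. The probability that two disjoint blocks are bad is at most $2n^2P(K,a)^2$.

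In the remaining case some block $i$ is bad, and all blocks $j$ with $|j-i|\ge2$ are good. The latter form a cluster $\mathcal C^-$ on the left and a cluster $\mathcal C^+$ on the right. The whole interval is $(a-2n_*/n)$-good if $|i|>n-n_*$, or if some edge joins $\mathcal C^-$ to $\mathcal C^+$. Given all other edges, the probability that no edge joins them is at most
\[
2\exp\Big(-\mu\sum_{x\in\mathcal C^-,\,y\in\mathcal C^+}(x-y)^{-2}\Big)\le C(n-|i|)^{-\mu\alpha^2},
\]
since both clusters have density at least $\alpha$ in each of their blocks. The sum of this bound over $|i|\le n-n_*$ is at most $1/100$ when $n_*$ is large. This proves \eqref{renorm}.

Let $n_j=(j+j_0)^2$ with $j_0$ large. Put $K_0=1$, $a_0=1$, $K_{j+1}=n_jK_j$ and $a_{j+1}=a_j-2n_*/n_j$. Then $a_j\geq(3+\alpha)/4$ for all $j$. For large $\lambda'$, the bound $P(K_j,a_j)\le(200\,n_{j+1}^4)^{-1}$ holds at $j=0$, and \eqref{renorm} propagates it to all $j$.

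An interval of length $n\in[2K_{j+1},2K_{j+2})$ is handled by one more application of \eqref{renorm} at scale $K_j$, with the factor $\lfloor n/(2K_j)\rfloor\in[n_j,n_{j+1}^2]$. For $n<2K_1$ it suffices to increase $\lambda'$. \qed

\end{document}
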